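\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainL}{Main Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\ME}{\mathcal{E}}
\newcommand{\MD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title[Siegel disks of bounded type]{Relatively compact Siegel disks of bounded type are quasi-disks}
\author{Claude}
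\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounded type Siegel disks are known to be quasi-disks for rational maps and for several families of transcendental entire functions. The most recent case, due to Yang, Zhang and Zhang, is the Siegel disk of $e^{1-\lambda}ze^z$ centered at $\lambda-1$.

We prove that a bounded type Siegel disk of an \textit{arbitrary} holomorphic map on an open subset of the sphere is a quasi-disk, provided that its closure lies in the domain of the map. In particular, a bounded type Siegel disk of an entire function is a quasi-disk if and only if it is bounded. Moreover, if $f'=Pe^Q$ for polynomials $P$ and $Q$, we prove that every cycle of bounded type Siegel disks of $f$ consists of quasi-disks, unless its boundary contains an asymptotic value with infinite orbit. The proofs use Dirichlet integrals instead of models and surgery.
\end{abstract}

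\maketitle

\section{Introduction}

\subsection{Backgrounds}

Let $U\subset\EC$ be open and let $f:U\to\EC$ be holomorphic. A \textit{Siegel disk} of $f$ is a maximal domain $\Delta\subset U$ admitting a conformal isomorphism $h:\D\to\Delta$ with
\[
f(h(\zeta))=h(e^{2\pi i\theta}\zeta),
\]
where the \textit{rotation number} $\theta$ is irrational. We say that $\Delta$ is of \textit{bounded type} if the continued fraction coefficients of $\theta$ are bounded, and \textit{relatively compact} if its closure in $\EC$ is contained in $U$.

Bounded type Siegel disks were shown to be quasi-disks by Douady and Herman for quadratic polynomials \cite{Dou87}, by Zakeri for cubic polynomials \cite{Zak99}, by Shishikura for all polynomials (unpublished), and by Zhang for all rational maps \cite{Zha11}. In the transcendental case, Zakeri \cite{Zak10} obtained the same conclusion for $Pe^Q$, with $P$ and $Q$ polynomials, when the disk is centered at the origin. This extended \cite{Gey01} and \cite{KZ09}. Ch\'eritat and Epstein treated certain maps with few singular values \cite{Che06}, \cite{CE18}. Recently Yang, Zhang and Zhang \cite{YZZ26} constructed a new premodel and proved that, for $\lambda=e^{2\pi i\theta}$ with $\theta$ of bounded type, the Siegel disk of $e^{1-\lambda}ze^z$ centered at $\lambda-1$ is a quasi-disk with the critical point $-1$ on its boundary.

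All these proofs rely on the global form of the map. For general holomorphic maps, the closest earlier result that we know is the following.

\begin{thm}[Graczyk--\'Swi\k{a}tek \cite{GS03}]\label{thm:GS}
The boundary of a relatively compact Siegel disk of bounded type contains a critical point.
\end{thm}

This theorem gives no information on the topology of the boundary. For other rotation numbers, the boundary of a relatively compact Siegel disk need not be locally connected \cite{Che11}.

\subsection{Main results}

Our first theorem makes no global assumption on the map.

\begin{thmx}\label{thm:A}
Let $f:U\to\EC$ be holomorphic, where $U\subset\EC$ is open. Then every relatively compact Siegel disk of $f$ of bounded type is a quasi-disk whose boundary contains a critical point of $f$.
\end{thmx}

The new assertion is that the disk is a quasi-disk; the critical point comes from Theorem \ref{thm:GS}. Both hypotheses are needed. By Petersen \cite{Pet04}, the conclusion forces the rotation number to be of bounded type. By Herman \cite{Her85}, the bounded type Siegel disk of $\lambda e^{z-\lambda}$ centered at $\lambda$ is unbounded, and then it is not a quasi-disk by the next corollary.

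\begin{cor}\label{cor:entire}
Let $\Delta$ be a periodic bounded type Siegel disk of a non-linear entire function. The following are equivalent: $\Delta$ is bounded; $\Delta$ is a quasi-disk; $\Delta$ is a Jordan domain in $\EC$.
\end{cor}

So for entire functions only the question of boundedness remains. Criteria for boundedness, under assumptions such as the absence of singular values on the boundary, were given by Rempe \cite{Rem08}. The next theorem puts no condition on the critical values, the center or the period.

\begin{thmx}\label{thm:B}
Let $f$ be a transcendental entire function with $f'=Pe^Q$, where $P$ and $Q$ are polynomials, and let $\Delta_0,\dots,\Delta_{m-1}$ be a cycle of bounded type Siegel disks of $f$. Suppose that $\bigcup_k\partial\Delta_k$ contains no finite asymptotic value with infinite forward orbit. Then every $\Delta_k$ is a bounded quasi-disk, and $\bigcup_k\partial\Delta_k$ contains a critical point of $f$.
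\end{thmx}

The derivative of $Pe^Q$ has the required form, and $0$ is its only possible finite asymptotic value. Hence Theorems \ref{thm:A} and \ref{thm:B} give the following.

\begin{cor}\label{cor:PQ}
Let $f=Pe^Q$ be non-linear with $P(0)=0$. Then every bounded type Siegel disk of $f$, of any period and with any center, is a quasi-disk, and the boundary of its cycle contains a critical point. In particular, this holds for $aze^z$ for every $a\in\C\setminus\{0\}$.
\end{cor}

Zakeri's theorem is the case of the fixed disk centered at $0$, and \cite[Theorem A]{YZZ26} is the case of the non-zero fixed disks of $aze^z$. The exponential map shows that the assumption on asymptotic values in Theorem \ref{thm:B} cannot be removed. We do not settle the question of boundedness for general entire functions, for instance in the cosine family (see \cite{Rem08}).

\subsection{Idea of the proof}

Following Shishikura, we show that the invariant curves $\gamma$ in $\Delta$ are uniform quasi-circles. For a function $\varphi$ on $\gamma$, let $\ME(\varphi)$ be the Dirichlet integral of its harmonic extension to the sphere. If the support of $\varphi$ has small harmonic measure as seen from the singular values, then $\ME(\varphi\circ f)$ exceeds $\ME(\varphi)$ by at most a summable error. Otherwise we lose a bounded factor. This replaces \'Swi\k{a}tek's cross-ratio inequality \cite{Swi88}. The fact that $f$ is only locally defined costs another summable error, controlled by an area integral, in the spirit of \cite{GS03}.

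Suppose that the curves degenerate, so that there are very wide families of arcs outside $\gamma$. We first show that such families cannot concentrate at a point of $\gamma$. Since wide families do not cross, we can then cut along one of them to get a function of small energy. A rotated copy of this function still has small energy, but it separates the two ends of the wide family, which is impossible.

The strategy of assuming a large degeneration, spreading it around by the rotation and using non-crossing is that of Dudko and Lyubich \cite{DL22}; see also \cite{Lim23} and \cite{DLL25}. These works use the Covering Lemma of Kahn and Lyubich \cite{KL09} for maps with a covering structure. Here its role is played by the elementary inequality \eqref{equ:D2}.

\medskip
\noindent\textbf{Organization of the paper.}
In \S\ref{sec:main} we state the Main Lemma and deduce Theorems \ref{thm:A} and \ref{thm:B} from it. The Main Lemma is proved in \S\ref{sec:lemma}, which uses only \S\ref{subsec:basic} and Definition \ref{def:dom}.

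\medskip
\noindent\textbf{Notations.}
Let $\D$ be the unit disk and $\T=\R/\Z$. We write $|x-y|$ for the distance in $\T$, $|I|$ for the length of an arc, and $I(x,\ell)$ for the closed arc with center $x$ and radius $\ell$. Put $t_+=\max\{t,0\}$. We fix a non-principal ultrafilter on the positive integers. Limits in $n$ are taken along it, and \textit{almost all $n$} means all $n$ in some member of it. Constants never depend on $n$.

\section{Proofs of the main results}\label{sec:main}

\subsection{Some basic properties}\label{subsec:basic}

A \textit{marked curve} is a map $\gamma(x)=h(e^{2\pi ix})$, $x\in\T$, where $h$ is a univalent map from a neighborhood of $\overline{\D}$ to $\EC$. Its \textit{sides} are $D=h(\D)$ and $\Omega=\EC\setminus\overline D$. For $z\notin\gamma$, let $\omega(z,\cdot)$ be the harmonic measure at $z$ of the side containing $z$, regarded as a measure on $\T$. If $\gamma'$ is another marked curve, its data are denoted by $h'$, $D'$, and so on.

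A \textit{test function} is a continuous real function in $W^{1,2}(\EC)$. Put $\MD(u,v)=2\pi\int\nabla u\cdot\nabla v$ and $\MD(u)=\MD(u,u)$. For a Lipschitz function $\varphi$ on $\T$, let $H\varphi$ be the test function which is harmonic off $\gamma$ and satisfies $H\varphi\circ\gamma=\varphi$. Define
\[
\ME(\varphi,\psi)=\MD(H\varphi,H\psi)\quad\text{and}\quad \ME(\varphi)=\ME(\varphi,\varphi).
\]
By the Dirichlet principle, every test function $u$ with $u\circ\gamma=\varphi$ satisfies
\begin{equation}\label{equ:Dir}
\MD(u,H\psi)=\ME(\varphi,\psi)\quad\text{and}\quad \MD(u)\ge\ME(\varphi).
\end{equation}
Suppose that $\eta$ is Lipschitz on the closure of each side and equals $1$ on $\gamma(\operatorname{supp}\varphi)$. Then \eqref{equ:Dir} and the identity $|\nabla(\eta u)|^2=\nabla u\cdot\nabla(\eta^2u)+u^2|\nabla\eta|^2$ give
\begin{equation}\label{equ:cut}
\MD(\eta H\varphi)=\ME(\varphi)+2\pi\int (H\varphi)^2|\nabla\eta|^2 .
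\end{equation}

Let $h^+:\EC\setminus\overline\D\to\Omega$ be conformal, and define the welding diffeomorphism $\phi$ of $\T$ by $\gamma(x)=h^+(e^{2\pi i\phi(x)})$. Consider the following symmetric measures on $\T\times\T$, which do not depend on the choice of $h^+$:
\[
\Lambda^0=\frac{\pi^2\,dx\,dy}{\sin^2\pi(x-y)},\qquad \Lambda^+=(\phi\times\phi)^*\Lambda^0,\qquad \Lambda=\Lambda^0+\Lambda^+ .
\]
Douglas' formula \cite[Chapter 2]{Ahl73}, applied on each side, gives
\begin{equation}\label{equ:Douglas}
\ME(\varphi,\psi)=\iint(\varphi(x)-\varphi(y))(\psi(x)-\psi(y))\,d\Lambda .
\end{equation}
If consecutive arcs $I_1,\dots,I_4$ partition $\T$ and $c_j=\sin\pi|\phi(I_j)|$, then
\begin{equation}\label{equ:cr}
\Lambda^+(I_1\times I_3)=\log\Big(1+\frac{c_1c_3}{c_2c_4}\Big).
\end{equation}
The same formula holds for $\Lambda^0$ with $\phi=\mathrm{id}$. We measure the degeneration of $\gamma$ by the finite number
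\[
K(\gamma)=\sup\big\{\Lambda\big(I(x,\ell)\times I(x,2\ell)^c\big):x\in\T,\ 0<\ell<1/4\big\}.
\]

A \textit{profile} is a Lipschitz function $\psi:\R\to[0,1]$ which is supported in $[-1,1]$ and equals $1$ near $0$. For $0<\ell\le1/4$, define $\psi_{x,\ell}$ on $\T$ by $\psi_{x,\ell}(x+\ell t)=\psi(t)$ for $|t|\le1$, and by $0$ elsewhere. The \textit{standard profile} is $b(t)=\min\{1,(2-2|t|)_+\}$.

\begin{lem}\label{lem:basic}
Suppose that $K(\gamma)\le K$.
\begin{itemize}
\item[(a)] If $I$ is an arc or $I=\T$, and $0<t\le\min\{|I|,1/2\}$, then
\[
\Lambda\{(x,y):x\in I,\ |x-y|>t\}\le 3K|I|/t.
\]
\item[(b)] $\ME(b_{x,\ell})\le48K$.
\item[(c)] If $\Lambda^+(I_1\times I_3)\ge\log2$ in \eqref{equ:cr}, then $\Lambda^+(I_2\times I_4)\le\log 2$.
\item[(d)] $h|_{\overline\D}$ extends to a quasiconformal map of $\EC$ with dilatation bounded in terms of $K$.
\end{itemize}
\end{lem}

\begin{proof}
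For (a), cover $I$ by at most $3|I|/t$ arcs of radius $t/3$. The function $b_{x,\ell}$ is $(2/\ell)$-Lipschitz and supported in an arc of length $2\ell$. So \eqref{equ:Douglas} and (a) give
\[
\ME(b_{x,\ell})\le2\int_0^{\ell/2}\frac{8t}{\ell^2}\cdot\frac{6K\ell}{t}\,dt=48K.
\]
Part (c) is immediate from \eqref{equ:cr}.

For (d), choose $h^+$ so that $\phi$ fixes $0$, $1/3$ and $2/3$. Apply \eqref{equ:cr} with $I_1=I(x,\ell)$ and $I_3=I(x,2\ell)^c$, where $\ell\le1/12$. Since $|\phi(I(x,2\ell))|\le2/3$, the numbers $c_j$ are comparable to $|\phi(I_j)|$ for $j=1,2,4$, and $c_2,c_4\le Cc_3$. Hence $|\phi(I_1)|\le Ce^K|\phi(I_j)|$ for $j=2,4$. Thus $\phi$ is quasisymmetric with a constant depending only on $K$. Extend $h$ by composing $h^+$ with a quasiconformal extension of $\phi$ to $\EC\setminus\D$.
\end{proof}

\subsection{Comparison of energies}

Fix positive numbers $K_n\to\infty$. Let $\gamma_n$ and $\gamma_n'$ be marked curves with energies $\ME_n$ and $\ME_n'$.

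\begin{defn}\label{def:dom}
We write $(\gamma_n')\prec(\gamma_n)$ if there are positive measures $\nu_n$ on $\T$ of uniformly bounded mass and, for each $\eps>0$, a constant $M=M(\eps)$, such that the following holds for almost all $n$. Let $\varphi,\psi\ge0$ be Lipschitz with $\varphi+\psi\le1$, and let $\varphi$ be supported in a closed (possibly empty) arc $I$ with $\nu_n(I)\le1$. Then
\begin{align}
\ME_n'(\varphi)&\le\ME_n(\varphi)+\nu_n(I),\label{equ:D1}\\
\ME_n'(\varphi+\psi)&\le\ME_n(\varphi+\psi)+M\ME_n(\psi)+\eps K_n\|\psi\|_\infty^2+M.\label{equ:D2}
\end{align}
\end{defn}

The relation $\prec$ is transitive. Indeed, suppose that $(\gamma'_n)\prec(\gamma_n'')\prec(\gamma_n)$, and add the two measures. Use \eqref{equ:D2} for the first relation with $\eps/2$, which gives a constant $M_1$. Then use \eqref{equ:D2} for the second relation with $\eps/(2+2M_1)$, both for the pair $(\varphi,\psi)$ and for the pair $(0,\psi)$.

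The following result is proved in \S\ref{sec:lemma}.

\begin{mainL}
Let $\theta$ be of bounded type and let $\gamma_n$ be marked curves with $K_n=K(\gamma_n)\to\infty$. Then $(\gamma_n(\,\cdot-\theta))\prec(\gamma_n)$ does not hold.
\end{mainL}

We now give two situations in which $\prec$ holds.

\begin{lem}\label{lem:conformal}
Let $\iota$ be univalent near a compact set $N$. If $\overline{D_n'}\subset N$ and $h_n=\iota\circ h_n'$ for all $n$, then $(\gamma_n')\prec(\gamma_n)$.
\end{lem}

\begin{proof}
Fix a smooth function $\chi$ which equals $1$ on $\iota(N)$ and has compact support in the image of $\iota$. Put $\nu_n(I)=2\pi\int\omega_n(z,I)|\nabla\chi(z)|^2$, a measure of mass $\MD(\chi)$. Let $\varphi:\T\to[0,1]$ be supported in $I$, where $I=\T$ is allowed. Then $(H\varphi)^2\le\omega_n(\cdot,I)$. Applying \eqref{equ:Dir} to $(\chi H\varphi)\circ\iota$, extended by zero, and then \eqref{equ:cut}, we get $\ME'_n(\varphi)\le\ME_n(\varphi)+\nu_n(I)$. This gives \eqref{equ:D1} and \eqref{equ:D2}.
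\end{proof}

Next let $F$ be a rational map or a transcendental entire function with a finite set $S\subset\EC$ of singular values. In the transcendental case we include $\infty$ in $S$. Let $\gamma'$ and $\gamma$ be marked curves with $F\circ h'=h$. For $s\notin\gamma$, let $G_s$ be the side of $\gamma$ containing $s$, and let $\zeta_s:G_s\to\D$ be the conformal map with $\zeta_s(s)=0$ and $\zeta_s(\gamma(0))=1$. Put $\omega_S=\sum_{s\in S\cap\Omega}\omega(s,\cdot)$.

\begin{lem}\label{lem:lift}
Let $\varphi:\T\to[0,1]$ be Lipschitz and supported in a closed arc $I\ne\T$ with $\omega_S(I)\le1/100$. There are a test function $u$ with $u\circ\gamma'=\varphi$ and an open set $O$, outside which $u$ vanishes, such that:
\begin{itemize}
\item[(a)] $\MD(u)\le\ME(\varphi)+C_0\,\omega_S(I)$, where $C_0\ge100$ is an absolute constant;
\item[(b)] $2\pi\int_O\nabla u\cdot\nabla(H\psi\circ F)=\ME(\varphi,\psi)$ for every Lipschitz $\psi$;
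\item[(c)] $F(O)$ is disjoint from $\{|\zeta_s|\le1/2\}$ for each $s\in S\cap\Omega$, and each point of $O\setminus\overline{D'}$ is joined to $\gamma'$ by a lift of a hyperbolic geodesic ray of $\Omega$ avoiding $S$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $\varphi\not\equiv0$. Identify $\Omega$ with the upper half-plane so that $\gamma(I)$ becomes $\{t\in\R:|t|\ge1\}\cup\{\infty\}$. Let $s=a+iy\in S\cap\Omega$. From $\omega(s,I)\le1/100$ we get $|a|<1$ and $y\le(1-|a|)/30$. Define
\[
\eta_s(z)=\min\{1,(|z-a|/y-3)_+\}.
\]
This function vanishes on the slit $[a,s]$ and on $\{|\zeta_s|\le1/2\}$. It equals $1$ near $\gamma(I)$, and its Dirichlet integral is an absolute constant. Comparing Poisson kernels gives $H\varphi(z)\le\omega(z,I)\le C\omega(s,I)$ for $|z-a|\le4y$. Put $\eta=\min_s\eta_s$ on $\Omega$ and $\eta=1$ on $\overline D$. By \eqref{equ:cut},
\[
\MD(\eta H\varphi)\le\ME(\varphi)+C_0\,\omega_S(I).
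\]

Let $W$ be the union of $D$, $\gamma(\operatorname{int}I)$ and $\Omega$ minus the slits. The slit half-plane is simply connected and contains no singular value. So the inverse branch $h'\circ h^{-1}$ of $F$ continues across $\gamma(\operatorname{int}I)$ to a univalent map $g$ on $W$. The test function $\eta H\varphi$ vanishes outside $W$. Hence the function $u$, equal to $(\eta H\varphi)\circ F$ on $g(W)$ and to zero elsewhere, is a test function with the same Dirichlet integral. Clearly $u\circ\gamma'=\varphi$. Put $O=g(W\cap\{\eta>0\})$. Now (a) is proved, and (b) follows from conformal invariance and \eqref{equ:Dir}. For (c), lift by $g$ the vertical rays going up to $\infty$.
\end{proof}

Suppose that $\chi:\EC\to[0,1]$ is Lipschitz and equals $1$ on $\gamma'\cup O$, that it vanishes near $\infty$ if $F$ is transcendental, and that almost every point has at most $d$ preimages under $F$ in $\{\chi>0\}$. The test function $u+\chi\cdot(H\psi\circ F)$ equals $\varphi+\psi$ on $\gamma'$. Expanding its Dirichlet integral and using Lemma \ref{lem:lift}(a) and (b), we obtain
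\begin{equation}\label{equ:mixed}
\ME'(\varphi+\psi)\le\ME(\varphi+\psi)+C_0\,\omega_S(I)+2d\,\ME(\psi)+2\|\psi\|_\infty^2\MD(\chi).
\end{equation}

\begin{cor}\label{cor:rational}
If $F$ is rational and $F\circ h_n'=h_n$ for all $n$, then $(\gamma_n')\prec(\gamma_n)$.
\end{cor}

\begin{proof}
Take $\nu_n=C_0\,\omega_{S}+2\,dx$, where $\omega_S$ is computed for $\gamma_n$. Lemma \ref{lem:lift}(a) gives \eqref{equ:D1}, and \eqref{equ:mixed} with $\chi\equiv1$ gives \eqref{equ:D2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

The following factorization is a variant of the known conformal modeling of holomorphic functions by rational maps (compare \cite{RY17}).

\begin{lem}\label{lem:factor}
Let $X\subset\C$ be a continuum and let $f$ be a non-constant holomorphic function near $X$. Then $f=F\circ\iota$ near $X$, where $F$ is rational and $\iota$ is univalent near $X$.
\end{lem}

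\begin{proof}
Let $N$ be a compact connected neighborhood of $X$ in the domain of $f$. Let $p$ be a polynomial with the same zeros as $(f')^2$ in $N$, counted with multiplicity. Choose a polynomial $q$ such that $(f-q)/p$ is holomorphic near $N$. By Runge's theorem, this function can be approximated uniformly on $N$ by a rational function $R$. Then $F=q+pR$ satisfies $F-f=(f')^2E$, where $E$ is holomorphic and as small as we wish on $N$.

Write $f(z+t)=f(z)+f'(z)t+t^2G(z,t)$ for $z\in N$ and small $t$. By the contraction principle, the equation
\[
w+w^2G(z,f'(z)w)=E(z)
\]
has a uniformly small solution $w(z)$, holomorphic in $\operatorname{int}N$. Then $\tau(z)=z+f'(z)w(z)$ satisfies $f\circ\tau=F$. If $E$ is small enough, $\tau$ is so close to the identity that it is univalent on a fixed smaller neighborhood of $X$, whose image contains $X$. Take $\iota=\tau^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
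Let $h:\D\to\Delta$ be the linearizing map. Choose $r_n$ strictly increasing to $1$, and put $\gamma_n(x)=h(r_ne^{2\pi ix})$ and $K_n=K(\gamma_n)$. Suppose that $K_n\to\infty$.

If $\overline\Delta=\EC$, then $f$ is rational, and we put $F=f$ and $\iota=\mathrm{id}$. Otherwise, after a M\"obius conjugacy, $\overline\Delta\subset\C$. Since $f(\overline\Delta)=\overline\Delta$, Lemma \ref{lem:factor} gives $f=F\circ\iota$ near $\overline\Delta$. The curves $\gamma_n'=\gamma_n(\,\cdot-\theta)$ satisfy $f\circ\gamma_n'=\gamma_n$. By Lemma \ref{lem:conformal} and Corollary \ref{cor:rational},
\[
(\gamma_n')\prec(\iota\circ\gamma_n')\prec(\gamma_n).
\]
This contradicts the Main Lemma.

So $K_n$ is bounded along a subsequence. By Lemma \ref{lem:basic}(d), the corresponding maps $h(r_n\zeta)$ extend to uniformly quasiconformal maps of $\EC$. They converge on $\D$ to the univalent map $h$. Hence a subsequence converges to a quasiconformal extension of $h$, and $\Delta$ is a quasi-disk. Its boundary contains a critical point by Theorem \ref{thm:GS}.
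\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
Passing to an iterate, we assume that $\Delta$ is fixed. By Theorem \ref{thm:A}, it remains to show that $\Delta$ is bounded if it is a Jordan domain in $\EC$. In that case $h$ extends to a homeomorphism $\overline\D\to\overline\Delta$. If $h(\zeta)=\infty$, then $h(e^{-2\pi i\theta}\zeta)$ is finite, and by continuity it is mapped to $\infty$. This is impossible for an entire function.
\end{proof}

\subsection{Cutting off the logarithmic singularities}

In the rest of this section, $f$ is transcendental and $f'=Pe^Q$. Then $f$ has finitely many critical points, and $f^{-1}$ has finitely many transcendental singularities, all of them logarithmic \cite[Chapter XI]{Nev70}. Let $Z\subset\C$ be the set of finite asymptotic values, and put $\widehat Z=Z\cup\{\infty\}\subset S$.

For a marked curve $\gamma$ and $s\notin\gamma$, define a smooth function on $\T$ and a number by
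\[
\xi_s(x)=x-\omega(s,[0,x])\quad(0\le x\le1),\qquad \delta_s(\gamma)=2\pi\int_{G_s}|\nabla H\xi_s|^2 .
\]

\begin{prop}\label{prop:entire}
Suppose that $f\circ h_n'=h_n$. Suppose also that, for almost all $n$, the curve $\gamma_n$ avoids $\widehat Z$ and $\delta_s(\gamma_n)\le CK_n$ for all $s\in\widehat Z$. Then $(\gamma_n')\prec(\gamma_n)$.
\end{prop}

\begin{proof}
We omit the index $n$ from the curves. For each large $L$ we shall construct a function $\chi$ for which \eqref{equ:mixed} holds with
\begin{equation}\label{equ:chi}
d\le CL\quad\text{and}\quad\MD(\chi)\le C(K_n/L+L),
\end{equation}
where $C$ does not depend on $L$. Since $L$ is arbitrary, the proof then ends as in Corollary \ref{cor:rational}.

\medskip
\textit{Step 1: angle functions.}
For $s\in\widehat Z$, consider
\[
a_s=\pm\tfrac1{2\pi}\arg\zeta_s+H\xi_s:\overline{G_s}\setminus\{s\}\to\T,
\]
with the plus sign if $s\in D$ and the minus sign if $s\in\Omega$. Then $a_s(\gamma(x))=x$. For $s\in Z$ we define a locally Lipschitz map $\vartheta_s:\C\setminus\{s\}\to\T$, of degree one around $s$, as follows.
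\begin{itemize}
\item If $s\in D$, put $\vartheta_s=a_s$ on $\overline D$ and $\vartheta_s=a_\infty$ on $\Omega$.
\item If $s\in\Omega$, put $\vartheta_s=0$ on $\overline D$ and $\vartheta_s=a_\infty-a_s$ on $\Omega$.
\end{itemize}
The \textit{oscillation} of a $\T$-valued function along a path means that of a continuous real lift. Since $|\xi_s|\le1$, the oscillation of $\vartheta_s$ is bounded by an absolute constant along $\gamma$, and along any hyperbolic geodesic arc in a side which avoids $s$ and $\infty$.

For $s\in\widehat Z$, put $\kappa_s=\min\{1,(4|\zeta_s|-1)_+\}$ on $G_s$ and $\kappa_s=1$ elsewhere. Let $\kappa=\min_s\kappa_s$. By the assumption on $\delta_s$,
\begin{equation}\label{equ:kappa}
\MD(\kappa)\le C\quad\text{and}\quad\int_{\{\kappa>0\}}|\nabla\vartheta_s|^2\le CK_n\quad(s\in Z).
\end{equation}

For $z\in\C\setminus f^{-1}(Z)$, let $\beta(z)$ be the infimum, over all paths from $\gamma'(0)$ to $z$ in $\C\setminus f^{-1}(Z)$, of the largest oscillation of the functions $\vartheta_s\circ f$, $s\in Z$. Then $\beta$ is locally Lipschitz, and $|\nabla\beta|\le\sum_s|\nabla(\vartheta_s\circ f)|$ almost everywhere. By Lemma \ref{lem:lift}(c), $\beta\le C$ and $\kappa\circ f=1$ on $\gamma'\cup(O\setminus D')$.

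\medskip
\textit{Step 2: counting sheets.}
Choose disjoint piecewise smooth arcs $\sigma_s$ from the points $s\in S\setminus\{\infty\}$ to $\infty$, avoiding $\gamma(0)$, such that $\vartheta_s$ has oscillation at most $C$ on $\sigma_s$ for $s\in Z$. To do this for $s\in Z$, move radially outwards in the coordinate $h^{-1}$ while in $D$, and radially inwards in the coordinate $\zeta_\infty$ while in $\Omega$. Then perturb slightly to make these arcs disjoint and to avoid $\gamma(0)$ and the other singular values. The remaining arcs are arbitrary.

A \textit{sheet} is a component of $f^{-1}(\C\setminus\bigcup_s\sigma_s)$, and $f$ is univalent on each sheet. Crossing $\sigma_s$ induces a permutation $\mu_s$ of the sheets. The non-trivial cycles of these permutations correspond to the critical points (finite cycles) and to the logarithmic singularities over $Z$ (infinite cycles). So their number, and the lengths of the finite ones, depend only on $f$.

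Two distinct non-trivial cycles share at most one sheet. Indeed, the lifts of $\sigma_s$ between consecutive sheets of a cycle are either rays from a critical point to $\infty$, or curves tending to $\infty$ in both directions. In both cases they separate the sheets of this cycle from each other in $\C$. The sheets of any other cycle can be joined without crossing these lifts. Call a sheet \textit{special} if it contains $\gamma'(0)$ or belongs to at least two non-trivial cycles. The number of special sheets is thus bounded in terms of $f$.

Consider a path from $\gamma'(0)$ along which all oscillations are less than $L$, where $L\ge1$. We may assume that it is in general position. Suppose that it reaches a non-special sheet in an infinite cycle of $\mu_s$. After its last visit to a special sheet it stays in this cycle, because the other permutations fix the non-special sheets of the cycle. If it has advanced $k$ steps along the cycle since then, its image has crossed $\sigma_s$ algebraically $\pm k$ times. So $\vartheta_s\circ f$ has oscillation at least $k-C$, and $k\le L+C$. Every other sheet which is reached is special or belongs to a non-trivial finite cycle. Therefore $\{\beta<L\}$ is contained in the closures of at most $CL$ sheets.

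\medskip
\textit{Step 3: the cutoff.}
Put $\chi=1$ on $\overline{D'}$ and $\chi=(\kappa\circ f)\cdot b(\beta/L)$ on $\C\setminus D'$, with $\chi=0$ where $\kappa\circ f=0$. For large $L$ this is a Lipschitz function equal to $1$ on $\gamma'\cup O$. Its support is compact in $\C$, since the closure of a sheet meets the preimage of a compact subset of $\C\setminus Z$ in a compact set. Step 2 gives $d\le CL$. Together with \eqref{equ:kappa}, it also gives $\MD(\chi)\le CL(1+K_n/L^2)$. This proves \eqref{equ:chi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Take the indices of the disks $\Delta_k$ modulo $m$. Choose conformal maps $h_k:\D\to\Delta_k$, $k\in\Z$, with
\[
f\circ h_k=h_{k+1}\quad\text{and}\quad h_{k+m}(\zeta)=h_k(e^{2\pi i\theta}\zeta).
\]
Let $r_n$ increase strictly to $1$, and put $\gamma_{k,n}(x)=h_k(r_ne^{2\pi ix})$ and $K_n=\max_kK(\gamma_{k,n})$. A given point lies on $\gamma_{k,n}$ for at most one $n$. We assume that $K_n\to\infty$ and look for a contradiction.

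Say that $z\in\EC$ is \textit{separated} from $(k,p)\in\Z\times\T$ if there are an arc $J$ centered at $p$ and a constant $C$ with the following property. For almost all $n$ there is a test function $v$ with $0\le v\le1$ and $\MD(v)\le CK_n$, which equals $1$ on $\gamma_{k,n}(J)$ and vanishes on a continuum containing $z$ and $h_k(0)$. Otherwise we say that $z$ is \textit{attached} to $(k,p)$. Note that being attached to $(k+m,p)$ is the same as being attached to $(k,p+\theta)$.

\begin{lem}\label{lem:attach}
The following statements hold.
\begin{itemize}
\item[(a)] For each $k$, a point $z$ is attached to $(k,p)$ for at most one $p$, and for none if $z\in\Delta_k$.
\item[(b)] Two points in the same component of $\EC\setminus\overline{\Delta_k}$ are attached to the same pairs $(k,p)$.
\item[(c)] Suppose that all points of $\widehat Z$ are separated from $(k+1,p)$. Then $\infty$ is separated from $(k,p)$. If $z\in\C$ is attached to $(k,p)$, then $f(z)$ is attached to $(k+1,p)$.
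\item[(d)] If $s$ is separated from $(k,p)$ for every $p$, then $\delta_s(\gamma_{k,n})\le CK_n$ for almost all $n$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose that, for some $\ell\le1/4$, we have $\omega(z,I(p,\ell))\le1/2$ with respect to $\gamma_{k,n}$ for almost all $n$. Put $u=Hb_{p,\ell}$. The set $\{u\le1/2\}$ contains $z$ and $h_k(0)$. It is connected, because it meets the curve in an arc and each of its components meets the curve by the minimum principle. By Lemma \ref{lem:basic}(b), the function $(2u-1)_+$ shows that $z$ is separated from $(k,p)$.

Two disjoint arcs cannot both have harmonic measure greater than $1/2$, so $p$ is unique. If $z\in\Delta_k$, the density of $\omega(z,\cdot)$ is uniformly bounded for large $n$, so there is no such $p$.

(b) Compose $v$ with a fixed diffeomorphism which has compact support in the component and takes one point to the other.

(c) Let $z\in\C$ be such that $f(z)$ is separated from $(k+1,p)$; for instance, $z=h_k(0)$. Let $v$ be the minimum of the test functions given by the definition for $f(z)$ and for the points of $\widehat Z$. It equals $1$ on $\gamma_{k+1,n}(J)$ for some fixed arc $J$ centered at $p$. It vanishes on a continuum $X$ containing $\widehat Z$, $f(z)$ and $h_{k+1}(0)$.

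The component $V$ of $\EC\setminus X$ containing $\gamma_{k+1,n}(J)$ is simply connected and contains no asymptotic value. Let $V'$ be the component of $f^{-1}(V)$ containing $\gamma_{k,n}(J)$. It is simply connected by the maximum principle. The map $f:V'\to V$ is a branched covering with at most $\deg P$ critical points counted with multiplicity, so it is proper of degree at most $\deg P+1$. The function equal to $v\circ f$ on $V'$ and to zero elsewhere is therefore a test function with Dirichlet integral at most $(\deg P+1)\MD(v)$. It vanishes on the continuum $\EC\setminus V'$, which contains $z$, $\infty$ and $h_k(0)$. So $z$ and $\infty$ are separated from $(k,p)$.

(d) Cover $\T$ by the interiors of finitely many arcs $J$ from the definition, each of length at most $1/2$. Let $\delta_0$ be a Lebesgue number of this cover. We claim that each of these arcs satisfies
\begin{equation}\label{equ:depth}
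\eps_J:=1-\omega(s,J)\ge e^{-CK_n}.
\end{equation}
If $s\in\Delta_k$, this holds because $\eps_J$ is bounded below. Otherwise $s\in\Omega$, and we work in the coordinate $\zeta_s$. Let $\zeta_0$ be the midpoint of the arc complementary to $J$. The zero set of $v$ contains a continuum in $\overline\Omega$ joining $s$ to this complementary arc. So for $\pi\eps_J<t<1$, the function $v$ takes both values $0$ and $1$ on $\{|\zeta-\zeta_0|=t\}\cap\overline\D$. By the Cauchy--Schwarz inequality, $\int|\nabla v|^2\ge\int_{\pi\eps_J}^1dt/(\pi t)$. This proves \eqref{equ:depth}.

By Douglas' formula, $\delta_s$ is the integral of $|\xi_s(x)-\xi_s(y)|^2$ against the measure $\Lambda^0$ or $\Lambda^+$ belonging to $G_s$. Pairs with $|x-y|>\delta_0$ contribute at most $CK_n$, by Lemma \ref{lem:basic}(a). Any other pair lies in some $J$. If $[x,y]$ denotes the subarc of $J$ between $x$ and $y$, then
\[
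|\xi_s(x)-\xi_s(y)|^2\le2|x-y|^2+2\,\omega(s,[x,y])^2 .
\]
Lemma \ref{lem:basic}(a) gives $\iint|x-y|^2\,d\Lambda\le3K_n$. In the coordinate $\zeta_s$, the integral of $\omega(s,[x,y])^2$ over $J\times J$ is
\[
2\int_0^{1-\eps_J}(1-\eps_J-t)\frac{\pi^2t^2}{\sin^2\pi t}\,dt\le C+C\log\frac1{\eps_J}.
\]
Now (d) follows from \eqref{equ:depth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show that no point of $\widehat Z$ is attached to any pair. Since $\theta$ is irrational, Lemma \ref{lem:attach}(a) implies the following.
\begin{itemize}
\item[$(*)$] For given $z$ and $p$, the point $z$ is attached to $(k,p)$ for at most $m$ integers $k$.
\end{itemize}
Suppose that some point of $\widehat Z$ is attached to a pair $(k,p)$. Keeping $p$ fixed, take $k$ maximal with this property, and let $s\in\widehat Z$ be attached to $(k,p)$. By Lemma \ref{lem:attach}(c), $s\ne\infty$, and $f^{\circ j}(s)$ is attached to $(k+j,p)$ for all $j\ge0$. By $(*)$, the orbit of $s$ is infinite. So $s\notin\partial\Delta_k$ by hypothesis, and $s\notin\Delta_k$ by Lemma \ref{lem:attach}(a).

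Take a disk $B\ni s$ disjoint from $\overline{\Delta_k}$. By Lemma \ref{lem:attach}(b) and (c), all points of $f^{\circ jm}(B)$ are attached to $(k+jm,p)$. Hence $f^{\circ jm}(B)\cap\Delta_k=\emptyset$ for all $j$, and $s$ is in the Fatou set by Montel's theorem. An entire function with finitely many singular values has no wandering domains \cite{EL92}, \cite{GK86}. So some Fatou component contains $f^{\circ jm}(s)$ for infinitely many $j$. This component is not $\Delta_k$, so it is disjoint from $\overline{\Delta_k}$. By Lemma \ref{lem:attach}(b), each of its points is attached to $(k+jm,p)$ for infinitely many $j$. This contradicts $(*)$.

Thus Lemma \ref{lem:attach}(d) and Proposition \ref{prop:entire} give $(\gamma_{k-1,n})\prec(\gamma_{k,n})$ for every $k$. Choose $k$ such that $K_n=K(\gamma_{k,n})$ for almost all $n$. By transitivity,
\[
(\gamma_{k,n}(\,\cdot-\theta))=(\gamma_{k-m,n})\prec(\gamma_{k,n}),
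\]
which contradicts the Main Lemma.

Hence $K_n$ is bounded along a subsequence. As in the proof of Theorem \ref{thm:A}, every $\Delta_k$ is a quasi-disk. It is bounded by Corollary \ref{cor:entire}. By Theorem \ref{thm:GS}, $\partial\Delta_0$ contains a critical point of $f^{\circ m}$, so some $\partial\Delta_k$ contains a critical point of $f$.
\end{proof}

\section{The degeneration of invariant curves}\label{sec:lemma}

In this section we prove the Main Lemma by contradiction. Assume that $K_n=K(\gamma_n)\to\infty$ and $(\gamma_n(\,\cdot-\theta))\prec(\gamma_n)$. Put $T\varphi=\varphi(\,\cdot+\theta)$. Then \eqref{equ:D1} and \eqref{equ:D2} hold with $\ME_n'(\varphi)=\ME_n(T\varphi)$.

We use the bounded type condition in the following standard form. There is $c>0$ such that, for every real $N\ge1$ and every $x\in\T$, the points $x+j\theta$ with $0\le j\le N$ are $c/N$-separated and $1/(cN)$-dense in $\T$.

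\subsection{The estimates along an orbit}

\begin{lem}\label{lem:orbit}
Given $A\ge1$ and $\eps>0$, there are constants $C(A,\eps)$ and $C(A)$ such that the following holds for almost all $n$. Let $0<\ell\le1/4$, $0\le j\le A/\ell$ and $y=x+j\theta$. Let $\varphi:\T\to[0,1]$ be Lipschitz.
\begin{itemize}
\item[(a)] If $\varphi$ is supported in $I(y,\ell)$, then
\[
\ME_n(T^j\varphi)\le C(A,\eps)\,(\ME_n(\varphi)+1)+\eps K_n .
\]
\item[(b)] Suppose that $\varphi$ is supported in $I(y,\rho\ell)$, where $\rho\le1$, and that $\nu_n(I(x+k\theta,\rho\ell))\le1$ for $1\le k\le j$. Then for $0\le t\le1$, the function $\Phi=(1-t)\varphi+t\,b_{y,\ell}$ satisfies
\[
\ME_n(T^j\Phi)\le\ME_n(\Phi)+C(A)\,(t^2K_n+1).
\]
\end{itemize}
\end{lem}

\begin{proof}
We apply $T$ successively to functions supported in the arcs $I_k=I(x+k\theta,\ell)$, for $k=j,\dots,1$. These arcs cover each point at most $1+2A/c$ times. So $\sum_k\nu_n(I_k)\le B$ for an integer $B=B(A)$. Call the step $k$ \textit{good} if $\nu_n(I_k)\le1$, and \textit{bad} otherwise. There are at most $B$ bad steps. By \eqref{equ:D1}, a good step increases the energy by at most $\nu_n(I_k)$.

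(a) At a bad step, use \eqref{equ:D2} with the first function equal to zero. For any $\eps'>0$, it shows that the energy $E$ becomes at most $(1+M(\eps'))E+\eps'K_n+M(\eps')$. At the $l$-th bad step counted from the end, take $\eps'=\eps_l$, where these numbers are defined successively by
\[
\eps_l\prod_{l'<l}(1+M(\eps_{l'}))=\eps/B,\qquad 1\le l\le B.
\]
Composing the inequalities gives (a).

(b) At a bad step, use \eqref{equ:D2} with $\eps=1$ for the translates of $(1-t)\varphi$ and $t\,b_{y,\ell}$. By Lemma \ref{lem:basic}(b), the energy increases by at most $(48M(1)+1)t^2K_n+M(1)$. Summing over all steps gives (b).
\end{proof}

\subsection{The degeneration does not concentrate at a point}

A \textit{window} is a sequence $w=(x_n,\ell_n)$ with $x_n\in\T$ and $0<\ell_n\le1/4$. Its \textit{capacity} is
\[
\capa(w)=\inf_\psi\,\lim_n\frac{\ME_n(\psi_{x_n,\ell_n})}{K_n}\in[0,48],
\]
where $\psi$ ranges over all profiles. We call $w$ \textit{free} if for every $A\ge1$ there is $\rho\in(0,1)$ such that, for almost all $n$,
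\begin{equation}\label{equ:free}
\nu_n(I(x_n+j\theta,\rho\ell_n))\le1\quad\text{for all }0\le j\le A/\ell_n .
\end{equation}
If $w$ is free, then so is $(x_n+j_n\theta,\rho\ell_n)$, for any fixed $\rho\in(0,1]$ and any integers $j_n\ge0$ with $j_n\ell_n$ bounded.

\begin{lem}\label{lem:free}
Every free window has capacity zero.
\end{lem}

\begin{proof}
Let $c_*\le48$ be the supremum of the capacities of free windows. Fix a free window $w=(x_n,\ell_n)$ and numbers $A\ge1$ and $0<t<1$. Choose $\rho\le1/4$ so small that \eqref{equ:free} holds and that the arcs in \eqref{equ:free} are pairwise disjoint. There are at least $A/\ell_n$ of these arcs. By Lemma \ref{lem:basic}(a), the set $\{|x-y|>\ell_n/4\}$ has $\Lambda_n$-measure at most $12K_n/\ell_n$. So one of the arcs, centered at $y_n=x_n+j_n\theta$, satisfies
\begin{equation}\label{equ:light}
\Lambda_n\{(x,y):x\in I(y_n,\rho\ell_n),\ |x-y|>\ell_n/4\}\le12K_n/A .
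\end{equation}

The window $(y_n,\rho\ell_n)$ is free. Hence there is a profile $\psi$ such that $\varphi_n=\psi_{y_n,\rho\ell_n}$ satisfies $\lim\ME_n(\varphi_n)/K_n\le c_*+t^2$. Put $b_n=b_{y_n,\ell_n}$. In formula \eqref{equ:Douglas} for $\ME_n(\varphi_n,b_n)$, the integrand is at most $1$. It vanishes unless one point lies in $I(y_n,\rho\ell_n)$ and the other lies outside $I(y_n,\ell_n/2)$. So \eqref{equ:light} gives $\ME_n(\varphi_n,b_n)\le24K_n/A$. Therefore $\Phi_n=(1-t)\varphi_n+tb_n$ satisfies
\[
\lim\frac{\ME_n(\Phi_n)}{K_n}\le(1-t)^2c_*+\frac{48t}{A}+49t^2 .
\]

Now $T^{j_n}\Phi_n=\Psi_{x_n,\ell_n}$ for the fixed profile $\Psi=(1-t)\psi(\,\cdot/\rho)+tb$. By Lemma \ref{lem:orbit}(b),
\[
\capa(w)\le(1-t)^2c_*+\frac{48t}{A}+(C(A)+49)\,t^2 .
\]
The right side does not depend on $w$, so we may replace the left side by $c_*$. Subtract $c_*$, divide by $t$ and let $t\to0$. This gives $c_*\le24/A$. Since $A$ is arbitrary, $c_*=0$.
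\end{proof}

\begin{prop}\label{prop:zero}
Every window has capacity zero.
\end{prop}

\begin{proof}
Let $w=(x_n,\ell_n)$, and put $w_A=(x_n+\lceil A/\ell_n\rceil\theta,\ell_n)$ for $A\ge0$. We claim that some $w_A$ is free. Otherwise we can choose successively $0=A_0<A_1<\cdots$ with the following property. For each $l$ and each $\rho\in(0,1)$, for almost all $n$, there is an integer $j$ such that
\[
A_l/\ell_n\le j<A_{l+1}/\ell_n\quad\text{and}\quad\nu_n(I(x_n+j\theta,\rho\ell_n))>1 .
\]
Fix an integer $N>\sup_n\nu_n(\T)$. For small $\rho$, the arcs $I(x_n+j\theta,\rho\ell_n)$ with $0\le j\le A_N/\ell_n$ are pairwise disjoint. For almost all $n$, at least $N$ of them have mass greater than $1$, which is impossible. This proves the claim.

By Lemma \ref{lem:free}, $\capa(w_A)=0$ for this $A$. By Lemma \ref{lem:orbit}(a), for every $\eps>0$ we have
\[
\capa(w)\le C(A+1,\eps)\capa(w_A)+\eps=\eps.\qedhere
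\]
\end{proof}

\subsection{Proof of the Main Lemma}

We first locate a wide family of arcs. By the definition of $K_n$, there are $x_n$ and $\ell_n$ such that
\[
\Lambda_n\big(I(x_n,\ell_n)\times I(x_n,2\ell_n)^c\big)\ge K_n/2 .
\]
By continuity, there is $L_n\in(2\ell_n,1/2)$ with $\Lambda_n(I(x_n,\ell_n)\times I(x_n,L_n)^c)=K_n/4$.

Suppose that $L_n/\ell_n\to\infty$. For every profile $\psi$ and almost all $n$, the function $\psi_{x_n,L_n/2}$ then equals $1$ on $I(x_n,\ell_n)$ and $0$ outside $I(x_n,L_n)$. By \eqref{equ:Douglas}, the window $(x_n,L_n/2)$ has capacity at least $1/4$. This contradicts Proposition \ref{prop:zero}. So there is a constant $A$ with $L_n\le A\ell_n$ for almost all $n$.

Restrict $\Lambda_n/K_n$ to $I(x_n,\ell_n)\times\big(I(x_n,L_n)\setminus I(x_n,2\ell_n)\big)$, and use the coordinates $(x_n+\ell_nu,\,x_n+\ell_nv)$. We obtain measures on $[-1,1]\times[-A,A]$ with masses in $[1/4,1]$. Choose $(u,v)$ in the support of their weak limit. Put $p_n=x_n+\ell_nu$ and $q_n=x_n+\ell_nv$, and let $d_n=|p_n-q_n|$ be their distance in $\T$. The restricted measures live on pairs at distance at least $\ell_n$. Hence $\ell_n/2\le d_n\le(A+1)\ell_n$ for almost all $n$, and
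\begin{equation}\label{equ:leaf}
c(\delta):=\lim\frac{\Lambda_n\big(I(p_n,\delta d_n)\times I(q_n,\delta d_n)\big)}{K_n}>0\quad\text{for all }0<\delta\le1/10 .
\end{equation}
Exchanging the two points if necessary, we assume that $q_n=p_n+d_n$.

\medskip
Next we cut along this family. Let $\eps'>0$. By Proposition \ref{prop:zero}, there are profiles $\psi$ and $\psi'$ such that
\[
\alpha_n=\psi_{p_n,d_n/10}\quad\text{and}\quad\alpha_n'=\psi'_{q_n,d_n/10}
\]
have energy at most $\eps'K_n$ for almost all $n$. For some fixed $0<\delta\le1/10$, they equal $1$ on $I_1=I(p_n,\delta d_n)$ and on $I_3=I(q_n,\delta d_n)$ respectively. Let $I_2$ and $I_4$ be the two complementary arcs. Define
\[
\varphi_n=(1-\alpha_n-\alpha_n')\,\mathbf 1_{[p_n,q_n]} .
\]
This function is Lipschitz, because $1-\alpha_n-\alpha'_n$ vanishes on $I_1\cup I_3$. Unless one of $x,y$ lies in $I_2$ and the other in $I_4$, we have
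\[
|\varphi_n(x)-\varphi_n(y)|\le|\alpha_n(x)-\alpha_n(y)|+|\alpha'_n(x)-\alpha'_n(y)| .
\]
By the cross-ratio formula, $\Lambda^0(I_1\times I_3)$ and $\Lambda^0(I_2\times I_4)$ are bounded in terms of $\delta$. So \eqref{equ:leaf} gives $\Lambda_n^+(I_1\times I_3)\to\infty$, and Lemma \ref{lem:basic}(c) shows that $\Lambda_n(I_2\times I_4)$ is bounded for almost all $n$. By \eqref{equ:Douglas},
\begin{equation}\label{equ:small}
\lim\ME_n(\varphi_n)/K_n\le4\eps' .
\end{equation}

\medskip
Finally we rotate. Choose integers $0\le j_n\le10/(c\,d_n)$ with $|j_n\theta-d_n/2|\le d_n/10$ in $\T$. The function $\varphi_n$ equals $1$ on $[p_n+d_n/10,\,q_n-d_n/10]$ and vanishes outside $[p_n,q_n]$, and $d_n\le1/2$. Hence $T^{j_n}\varphi_n$ equals $1$ on $I(p_n,d_n/10)$ and $0$ on $I(q_n,d_n/10)$. By \eqref{equ:Douglas} and \eqref{equ:leaf},
\[
\lim\ME_n(T^{j_n}\varphi_n)/K_n\ge c_0:=c(1/10)>0,
\]
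where $c_0$ does not depend on $\eps'$. On the other hand, apply Lemma \ref{lem:orbit}(a) with $\ell=d_n/2$, $A=\max\{1,5/c\}$ and $\eps=c_0/2$. Together with \eqref{equ:small}, it gives
\[
c_0\le4\,C(A,c_0/2)\,\eps'+c_0/2 .
\]
This is false for small $\eps'$. The Main Lemma is proved, and with it Theorems \ref{thm:A} and \ref{thm:B}.\qed

\end{document}
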